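\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\bu{\mathbf{u}}
\def\ba{\mathbf{a}}
\def\bb{\mathbf{b}}
\def\bn{\mathbf{n}}
\def\bV{\mathbf{V}}
\def\cc{\mathfrak{c}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[3D massless Vlasov-Maxwell]{Sharp decay and scattering for large solutions of the $3D$ massless Vlasov-Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $3D$ massless Vlasov-Maxwell system disperses for large data. For any smooth compactly supported particle distribution and any smooth field that is Coulomb outside a ball, we construct a global weak solution which has uniformly bounded momenta, decays pointwise at the optimal rate, and scatters linearly. Every classical solution coincides with it. We assume no smallness, symmetry or neutrality, and particles may reach zero momentum. The proof combines a conformal inversion with an estimate, uniform in the rest mass, for the $3/2$-variation of the momentum along trajectories.
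\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A collisionless plasma whose particles have energies far above their rest energy is modeled by setting the rest mass to zero in the relativistic Vlasov-Maxwell system. For finitely many species with charges $e_k\in\R$ and a common rest mass $m\in[0,1]$, and with the speed of light equal to one, the system is
\be\label{VM}
(\textup{VM}_m)\qquad\left\{\begin{array}{l}
\p_tf_k+\hat v\cdot\nabla_xf_k+e_k(E+\hat v\times B)\cdot\nabla_vf_k=0,\\[2pt]
\p_tE=\nabla\times B-j,\quad \p_tB=-\nabla\times E,\quad\nabla\cdot E=\rho,\quad\nabla\cdot B=0,\\[2pt]
\displaystyle(\rho,j)=\sum_ke_k\int_{\R^3}(1,\hat v)f_k\,dv,
\end{array}\right.
\ee
where $v^0=\sqrt{m^2+|v|^2}$ is the energy of a particle and $\hat v=v/v^0$ is its velocity.

For $m>0$, DiPerna-Lions \cite{DL} constructed global weak solutions, and Glassey-Strauss \cite{GS1} showed that a classical solution continues as long as its momentum support is bounded. Decay is known for small data \cite{GS2}, and for a small distribution in a large field \cite{WY,Big3}. Very recently, OpenAI \cite{OAI} proved global regularity for one species and large data. That theorem bounds the momenta on each finite time interval. The bound may grow with the interval, and no decay is obtained.

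Less is known for $m=0$. The velocity $v/|v|$ is discontinuous at $v=0$, and Bigorgne \cite[Proposition 8.1]{Big1} found smooth data with no local classical solution. In \cite{Big2} he proved global existence and almost optimal decay for small neutral data that vanish near $v=0$. Smallness is also what keeps the particles away from $v=0$ there.

It is natural to ask what happens without these restrictions. Can the particles of a large solution be accelerated without bound, or stay together, or must they disperse as free particles do? In this paper we answer this question for localized data of any size: the momenta stay bounded for all time, and the solution disperses at the free rate.

\subsection{A review of the large data argument for massive particles}

Call the particle whose momentum is being estimated the \emph{receiver}, and call the particles on its backward light cones the \emph{sources}. Let $\theta$ and $\phi$ be the angles that the velocities of a source and of the receiver make with the light ray joining them.

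We use three ideas from \cite{OAI}. First, when $\theta\ll\phi$, the force exerted by a source is a time derivative up to milder terms \cite[Lemma 6.1]{OAI}. Second, particles that change direction rarely cannot stay close to each other for long; this adapts the method of Pfaffelmoser \cite{Pf}. Third, if the largest momentum $P$ needs a time $c/\log P$ to double, then it stays finite. Integration by parts in time along the particle, with the resonance compensated by the smallness of transverse components, appears on the Fourier side in Wang \cite{Wang}. For estimates of time integrated momentum increments, see also Cheverry-Ibrahim \cite{CI}.

\subsection{The small mass issue}

For $m=0$ the system is conformally invariant. A bound on the momenta over a \emph{finite} time in an inverted frame therefore gives decay over an \emph{infinite} time in the original frame. This is the conformal method, see \cite{CBC,BSZ}, and \cite{JTV} for massless Vlasov matter. Since classical solutions need not exist, we have to prove the bound for $m>0$, uniformly in $m$.

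The difficulty is that the field radiated by a source contains the factor $\theta^{-2}$, which is integrated against $\theta\,d\theta$. Only the mass cuts this integral off, at $\theta\sim m/v^0$. The usual bound for the absolute value of the force thus diverges as $m\to0$. On the other hand, integration by parts in time produces the acceleration of the receiver, and in \cite{OAI} this term is controlled by an absolute bound for the force.

\subsection{The $3/2$-variation of the momentum}

We never differentiate the velocity of the receiver. Instead of the total variation of the momentum, we estimate its $3/2$-variation. The contribution of each dyadic range with $\theta\ll\phi$ is then a nonlinear Young integral \cite{Young,CG}, whose size interpolates between a bound for the force and a bound for the potential. The potential carries a factor $\theta^3$, which removes the divergence.

The same norm shows that a particle changes its direction by an angle $\sigma$ at most $O(\sigma^{-3/2})$ times on the relevant time scale. Since $3/2<2$, this is enough to sum over small angles. One bootstrap assumption thus handles both points.

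\subsection{The main result of this paper}

We call the data \emph{admissible} if $0\le f_{k,0}\in C_c^\infty(\R^3_x\times\R^3_v)$ is supported in $\{|x|<1\}$, the fields $E_0,B_0$ are smooth and satisfy the two divergence constraints, and
\[
E_0=\frac{Qx}{4\pi|x|^3},\qquad B_0=0\qquad\text{for }|x|\ge1,
\]
where $Q$ is the total charge. The radius one is only a normalization, because \eqref{VM} is invariant under
\be\label{scaling}
(f_k,E,B)\mapsto\big(\lambda^2f_k(\lambda t,\lambda x,v),\ \lambda E(\lambda t,\lambda x),\ \lambda B(\lambda t,\lambda x)\big).
\ee
A \emph{weak solution} has bounded $f_k$, compactly supported locally in time, and $(E,B)\in C([0,\infty);L^2)$. It satisfies \eqref{VM} with its initial conditions in the sense of distributions, the Vlasov equation being written in divergence form. We put $v_r=v\cdot x/|x|$.

\begin{theorem}\label{main}
Let $m=0$. For any admissible data, \eqref{VM} has a global weak solution with $0\le f_k\le\|f_{k,0}\|_{L^\infty}$ and the following properties, where $C$ depends only on the data and the charges.
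\begin{enumerate}[(i)]
\item On the support of $f_k$ we have $|x|\le1+t$ and
\be\label{support}
(1+t+|x|)^2(v^0-v_r)+(1+|t-|x||)^2(v^0+v_r)\le C.
\ee
In particular $|v|\le C$ for all time, and
\be\label{decay}
\int_{\R^3}f_k(t,x,v)\,dv\le\frac{C}{(1+t+|x|)^2(1+|t-|x||)^4}.
\ee
If $f_{k,0}\not\equiv0$, then also $\|\int f_k(t)\,dv\|_{L^\infty_x}\ge C^{-1}(1+t)^{-2}$.
\item There are functions $f_{k,+}\in L^1\cap L^\infty$, with the same integrals as $f_{k,0}$, and a finite energy solution $(E_+,B_+)$ of the vacuum Maxwell equations such that, as $t\to\infty$,
\[
f_k(t,x+t\hat v,v)\rightharpoonup f_{k,+}(x,v)\ \text{ weakly in }L^1,\qquad\|(E-E_+,B-B_+)(t)\|_{L^2}\le Ct^{-1/3}.
\]
\item Any $C^1$ solution on $[0,T]$ with the same data and compactly supported $f_k$ coincides with this solution. In particular, it satisfies \eqref{support} and \eqref{decay} with $C$ independent of $T$.
\end{enumerate}
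\end{theorem}

The solution is a limit of massive solutions, for which we prove the following.

\begin{theorem}\label{massive}
For $0<m\le1$ and admissible data, \eqref{VM} has a unique global smooth solution. It satisfies \eqref{support} and \eqref{decay} for $0\le t\le T_m:=\frac12m^{-1/3}-2$, with $C$ independent of $m$.
\end{theorem}

\begin{remark}
For one species, the existence part of Theorem \ref{massive} is due to \cite{OAI}. By \cite{Big1}, weak solutions cannot be avoided in Theorem \ref{main}. We do not prove that they are unique, and we prove no pointwise bound for the field. For small data vanishing near $v=0$, \cite{Big2} gives such bounds and needs no compact support.
\end{remark}

The paper is arranged in the following way.
\begin{enumerate}
\item[$\bullet$] Section \ref{prelim} contains notation and three general lemmas.
\item[$\bullet$] In section \ref{variable}, we state the momentum bound for systems with a variable mass and perform the conformal inversion.
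\item[$\bullet$] In section \ref{setup}, we split the force into \emph{non-collinear} and \emph{collinear} terms, close the bootstrap, and prove the theorems.
\item[$\bullet$] In sections \ref{noncol} and \ref{col}, we estimate these two kinds of terms, assuming Lemma \ref{occupation}. That lemma is proved in section \ref{proofocc}.
\end{enumerate}

\section{Preliminaries}\label{prelim}

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the data and the charges, and $A\sim B$ if $A\lesssim B\lesssim A$. A dyadic number is an integer power of two. For fixed $\alpha,\beta>0$,
\be\label{dyadic}
\sum_{\lambda\text{ dyadic}}\min\{A\lambda^\alpha,B\lambda^{-\beta}\}\lesssim A^{\frac\beta{\alpha+\beta}}B^{\frac\alpha{\alpha+\beta}}.
\ee
For a continuous vector valued function $g$ on a compact interval $I$, we define the seminorm
\[
[g]_I:=\sup_{t_0<\dots<t_n}\Big(\sum_i|g(t_{i+1})-g(t_i)|^{3/2}\Big)^{2/3},\qquad t_i\in I.
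\]
It is countably subadditive in $g$, and subadditive under unions of adjacent intervals. If $\Var g$ is the total variation, then
\be\label{interp}
[g]_I\le\Var g,\qquad[g]_I\le(\Var g)^{2/3}(2\sup|g|)^{1/3}.
\ee
If $[g]_I\le1$ and $\delta>0$, then $I$ is the union of at most $1+\delta^{-3/2}$ intervals $[t_i,t_{i+1}]$ on which $|g-g(t_i)|\le\delta$. To see this, let $t_{i+1}$ be the first time after $t_i$ with $|g-g(t_i)|=\delta$.

\begin{lemma}\label{young}
Let $\ba:I\to\R^4$ be continuous with $[\ba]_I\le1$, and let $0<\phi\le8$, $A>0$. Let $\Psi(t,\bb)$ be Lipschitz in $t$ and smooth in $\bb$. Suppose that
\[
|\Psi|\le A,\qquad|\p_t\Psi|+\phi|\nabla_\bb\p_t\Psi|\le\omega(t)\qquad\text{whenever }|\bb-\ba(t)|\le\phi/8.
\]
Put $H=\int_I\omega$, $A'=\phi^{-3/2}A$ and $\mc Q(t)=\int_{\inf I}^t(\p_t\Psi)(s,\ba(s))\,ds$. Then
\[
[\mc Q]_I\lesssim\min\{H,\ H^{2/3}A'^{1/3}\}.
\]
\end{lemma}
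\begin{proof}
We have $[\mc Q]_I\le H$, so we may assume $A'\le H$. Let $\lambda=(A'/H)^{2/5}$, and split $I$ into $O((\lambda\phi)^{-3/2})$ intervals $[t_i,t_{i+1}]$ on which $|\ba-\ba(t_i)|\le\lambda\phi/8$. Define $\mc Q_1$ like $\mc Q$, with $\ba$ replaced by $\ba(t_i)$ on $[t_i,t_{i+1}]$. Then $\Var(\mc Q-\mc Q_1)\le\lambda H$ and $\Var\mc Q_1\le H$.

On each interval $\mc Q_1$ differs from $\Psi(\cdot,\ba(t_i))$ by a constant, so it oscillates by at most $2A$. Let $\mc Q_2$ be its piecewise linear interpolant at the points $t_i$. Then $\Var\mc Q_2\lesssim\lambda^{-3/2}A'$, $\Var(\mc Q_1-\mc Q_2)\le2H$ and $|\mc Q_1-\mc Q_2|\le4A$. By \eqref{interp},
\[
[\mc Q]_I\lesssim\lambda H+\lambda^{-3/2}A'+H^{2/3}A^{1/3}\lesssim H^{3/5}A'^{2/5}+H^{2/3}A'^{1/3}\lesssim H^{2/3}A'^{1/3}.\qedhere
\]
\end{proof}

\begin{lemma}[The Glassey-Strauss criterion]\label{GS}
For $m>0$ and admissible data, \eqref{VM} has a unique smooth solution on a maximal interval $[0,T^*)$, with $f_k$ compactly supported on compact subintervals. If $T^*<\infty$, then the momentum support is unbounded on $[0,T^*)$.
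\end{lemma}
\begin{proof}
See \cite{GS1}, and \cite[Theorems 1.1 and 1.2]{LS} for this formulation.
\end{proof}

\begin{lemma}\label{averaging}
Let $\varphi\in C_c^\infty(\R^3\setminus\{0\})$. If $(\p_t+\hat v\cdot\nabla_x)g=g_0+\nabla_v\cdot g_1$ on $\R^{1+3}\times\R^3$, then
\[
\Big\|\int g\varphi\,dv\Big\|_{L^2_tH^{1/4}_x}\le C_\varphi\big(\|g\|_{L^2}+\|g_0\|_{L^2}+\|g_1\|_{L^2}\big),
\]
with $C_\varphi$ independent of $m\in[0,1]$.
\end{lemma}
\begin{proof}
This is the averaging lemma of \cite{DL}; we check the uniformity. Take the Fourier transform in $(t,x)$, and let $|\xi|\ge1$ and $\omega=\xi_0+\hat v\cdot\xi$. On the support of $\varphi$ we have $|\nabla_v\omega|\lesssim|\xi|$ and, by polar coordinates, $|\{v:|\omega|\le\lambda\}|\lesssim\lambda/|\xi|$, uniformly in $m$. Split the integral smoothly at $|\omega|=|\xi|^{1/2}$. Where $|\omega|$ is large, use the equation and integrate by parts in $v$. By Cauchy-Schwarz, each part gains $|\xi|^{-1/4}$.
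\end{proof}

\section{The Vlasov-Maxwell system with a variable mass}\label{variable}

\begin{definition}\label{system}
Let $0<T\le L\le1$ and $\mc C=\{(t,x):0\le t\le T,\ |x|\le L-t\}$. A \emph{system of size $C_0$} on $\mc C$ consists of a smooth function $M:\mc C\to(0,1]$, fields $E,B$, and compactly supported distributions $f_k$ with the following properties, where now $v^0=\sqrt{M^2+|v|^2}$ and $\hat v=v/v^0$.
\begin{enumerate}[(a)]
\item The last two lines of \eqref{VM} hold, and $\|(E,B)(0)\|_{C^1}\le C_0$.
\item Each $f_k$ is constant along a volume preserving flow $(Y(s),V(s))$ with $\dot Y=\hat V$. For a \emph{particle}, that is, a trajectory in the support of $f_k$, the vector $\bV:=(V,M(s,Y))\in\R^4$ satisfies
\be\label{motion}
\big|\dot\bV-\big(e_k(E+\hat V\times B),0\big)\big|\le C_0.
\ee
\item $0\le f_k\le C_0$, and $v^0\le C_0$ on the support of $f_k(0)$.
\item $E,B,f_k$ are continuous. They and the vector fields of the flows are smooth up to the boundary on each side of a smooth spacelike hypersurface.
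\end{enumerate}
\end{definition}

No quantitative bound is imposed in (d), and no lower bound is imposed on $M$. Note that $V^0=|\bV|$. A particle is followed until it leaves $\mc C$; traced backward, it stays in $\mc C$.

\begin{theorem}\label{momentum}
There is a constant $C$, depending only on $C_0$ and the charges, such that every particle of a system of size $C_0$ satisfies
\[
|\bV(t)|\le C,\qquad|\bV(t)-\bV(t')|\le C|t-t'|^{1/2}.
\]
\end{theorem}
\begin{proof}
Postponed to subsection \ref{proofmomentum}.
\end{proof}

We now bring the long time problem into this form. Let $0<m<1/64$, and suppose that \eqref{VM} has a global smooth solution with admissible data. Extend it to $-1\le t\le0$ by setting $f_k=f_{k,0}(x-t\hat v,v)$ and solving the Maxwell equations with the resulting conserved current. On this slab $(\rho,j)$, and hence $(E,B)$, are bounded in every $C^N$ uniformly in $m$. For all $t\ge-1$ and $|x|\ge1+|t|$, the $f_k$ vanish and the field is the Coulomb field. Put
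\be\label{inversion}
\bar t=t+3,\qquad\Omega=\frac1{\bar t^2-|x|^2},\qquad\tilde t=\frac12-\Omega\bar t,\qquad\tilde x=\Omega x.
\ee
The Minkowski metrics of the two frames satisfy $\tilde g=\Omega^2g$, and $\frac12-\tilde t\mp|\tilde x|=(\bar t\pm|x|)^{-1}$. We define $\tilde E,\tilde B$ as the components of the same electromagnetic $2$-form $F$ in the new coordinates, and we set
\[
\xi=-v^0dt+v\cdot dx=-\tilde v^0d\tilde t+\tilde v\cdot d\tilde x,\qquad\tilde f_k(\tilde t,\tilde x,\tilde v)=f_k(t,x,v),\qquad M=m/\Omega.
\]
Since $\p_{\tilde t}=(\bar t^2+|x|^2)\p_t+2\bar t\,x\cdot\nabla_x$, we have
\be\label{confenergy}
\tilde v^0=\tfrac12(\bar t+|x|)^2(v^0-v_r)+\tfrac12(\bar t-|x|)^2(v^0+v_r).
\ee

\begin{lemma}\label{conformal}
The functions $M,\tilde E,\tilde B,\tilde f_k$ form a system of size $C_0$ on
\[
\mc C_m=\{\tilde t\ge0,\ |\tilde x|\le\tfrac12-m^{1/3}-\tilde t\},
\]
with $C_0$ independent of $m$. This cone contains the image of $\{0\le t\le T_m,\ |x|\le1+t\}$.
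\end{lemma}
\begin{proof}
The cone corresponds to $\{\bar t\ge1+\sqrt{1+|x|^2},\ \bar t+|x|\le m^{-1/3}\}$. This set lies in $\{t\ge-1\}$ and contains the stated region. On it, $M\le m^{1/3}$ and $|\nabla_{\tilde t,\tilde x}M|\le4m\bar t/\Omega\le4$.

For $t\ge0$, the characteristics are the orbits on $\{H=0\}$ of $H=\frac12(g^{-1}(\xi,\xi)+m^2)$, for the canonical symplectic form twisted by $e_kF$. For $t<0$, the same holds without the twist. Since
\[
\Omega^{-2}H=\tfrac12\big(\tilde g^{-1}(\xi,\xi)+M^2\big),
\]
we have $(\tilde v^0)^2=M^2+|\tilde v|^2$, and the same orbits solve
\[
\frac{d\tilde x}{d\tilde t}=\frac{\tilde v}{\tilde v^0},\qquad\frac{d\tilde v}{d\tilde t}=\mathbf 1_{t\ge0}\,e_k\Big(\tilde E+\frac{\tilde v}{\tilde v^0}\times\tilde B\Big)-\frac M{\tilde v^0}\nabla_{\tilde x}M.
\]
This vector field is divergence free. For $t<0$ the particles lie in a fixed compact set, where the fields are uniformly bounded. Hence (b) holds. Property (d) holds with the hypersurface $\{t=0\}$.

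The Maxwell equations for the $2$-form $F$ are conformally invariant when the current is regarded as a vector density. This density is $\sum_ke_k\int f_k\,\p_\xi H\,\delta(H)\,d^4\xi$, taken over the future sheet. It is unchanged by a change of coordinates and by the replacement of $H$ with $\Omega^{-2}H$. So the equations in (a) hold.

Finally, $\{\tilde t=0\}$ is the hyperboloid $\bar t=1+\sqrt{1+|x|^2}$. It meets $\{|x|\le1+|t|\}$ in a fixed compact subset of $\{-1\le t<0\}$, where all the data are uniformly bounded. On the rest of it, $|\tilde x|\ge1/5$ and the field is Coulomb. The Coulomb field keeps its form, because $|x|^{-2}d|x|\wedge dt=|\tilde x|^{-2}d|\tilde x|\wedge d\tilde t$. This proves (c) and the bound in (a).
\end{proof}

\section{Set-up of the momentum estimate}\label{setup}

Except in subsection \ref{proofmain}, we work from now on with a fixed system of size $C_0$. Implicit constants depend only on $C_0$ and the charges.

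\subsection{The retarded force}

We label the particles by $z=(k,Y(0),V(0))$. Let $\mu$ be the measure $f_k(0,y,v)\,dy\,dv$ on labels, let $e_z$ be the charge, and let $f=\sum_kf_k$. Given $(t,x)\in\mc C$, a label with $|x-Y(0)|<t$ meets the backward light cone of $(t,x)$ at exactly one time $s$. Integrals in $\mu$ run over these labels, and source quantities are evaluated at $(s,Y(s))$. We write
\[
r=t-s=|x-Y|,\qquad n=\frac{x-Y}r,\qquad\bn=(n,0),\qquad u=\hat V,\qquad\bu=\frac\bV{|\bV|},
\]
and $d_u=1-n\cdot u=\frac12|\bu-\bn|^2$. The flow preserves volume and crosses the cone at the rate $d_u$, so
\be\label{labels}
\int g\,d\mu=\int_{|x-y|<t}\int_{\R^3}g\,d_u\,f(t-|x-y|,y,v)\,dv\,dy.
\ee

By \eqref{motion}, the local energy conservation law holds up to an error $O(\int f\,dv)$, whose space-time integral is $O(1)$. Put $G=1+|E+n\times B|$. Integrating over truncated cones gives
\be\label{energy}
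\int\Big(|E|^2+|B|^2+\int v^0f\,dv\Big)dy\lesssim1,\qquad\int_{|x-y|<t}\Big(G^2+\int v^0d_uf\,dv\Big)dy\lesssim1.
\ee
The first integral is over any time slice of $\mc C$, and the second is over any backward cone with vertex in $\mc C$; compare \cite[Proposition 2.2]{LS}. Since $E+u\times B=E+n\times B+(u-n)\times B$, we also have
\be\label{accel}
|\dot\bu|+\frac{|\dot V^0|}{V^0}\lesssim\frac{G+|\bu-\bn||B|}{V^0}.
\ee

The retarded potentials are $\frac1{4\pi}\int e_z\frac{(1,u)}{rd_u}d\mu$. Differentiating them gives the Glassey-Strauss representation \cite{GS1}, in the form used in \cite[Section 3]{OAI}:
\be\label{LW}
4\pi(E,B)=O(1)+\int e_z(\mc E,n\times\mc E)\,d\mu,\qquad\mc E=\frac{(1-|u|^2)(n-u)}{r^2d_u^3}+\frac{(n-u)(n\cdot\dot u)-d_u\dot u}{rd_u^3}.
\ee
The term $O(1)$ has two parts. One is a free wave, bounded by the $C^1$ norm of the initial field. The other comes from the boundary of the set of labels, and is at most a constant times
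\[
\frac1t\int_{|x-y|=t}\int\frac{|n-u|}{d_u}f(0,y,v)\,dv\,dS\lesssim\sup_{y,n}\int_{v^0\le C_0}\frac{dv}{|\bu-\bn|}\lesssim1.
\]
In the last step we used that, for any unit vector $\bb\in\R^4$ and $\delta\lesssim1$,
\be\label{volume}
|\{v:v^0\le4p,\ |\bu-\bb|\le\delta\}|\lesssim p^3\delta^2.
\ee
Indeed, this set lies within distance $4p\delta$ of a segment of length at most $4p$.

\subsection{The bootstrap assumption}

Suppose that $V^0\le P$ for all particles, where $P\ge3$. For a small $\kappa\in(0,1)$, on which implicit constants do not depend, we define
\be\label{timescale}
h(w):=\kappa^2\min\Big\{\frac{w^2}{P^2},\frac w{P\log P}\Big\}.
\ee
We assume that, for every particle and every time $t$,
\be\label{bootstrap}
[\bV]_{[t-h(w),t]\cap[0,T]}\le w/4,\qquad\text{where }w=V^0(t).
\ee
On such an interval we then have $\frac34w\le V^0\le\frac54w$ and $[\bu]\le1$.

We single out one particle, the receiver. We denote its position by $X(t)$, its velocity by $a(t)$, its vector $\bV$ by $\bV_X$, and we put $\ba=\bV_X/|\bV_X|$. Fix a time $t_1$, and let
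\[
w=|\bV_X(t_1)|,\qquad0<\tau\le h(w),\qquad I=[t_1-\tau,t_1]\cap[0,T].
\]
From now on $x=X(t)$, $t\in I$, and $d_a=1-n\cdot a=\frac12|\ba-\bn|^2$. For a fixed label, differentiating $t-s=|X(t)-Y(s)|$ gives
\be\label{rates}
\frac{ds}{dt}=\frac{d_a}{d_u},\qquad\frac{dr}{dt}=1-\frac{d_a}{d_u},\qquad\frac{dn}{dt}=\frac1r\Pi_n\Big(a-\frac{d_a}{d_u}u\Big),
\ee
where $\Pi_n$ is the projection onto $n^\perp$.

\begin{definition}
For dyadic $p,R,\theta,\phi,\sigma$, the \emph{cell} $\cc=(p,R,\theta,\phi,\sigma)$ is the set of $(t,y,v)$ with $t\in I$ for which
\[
v^0,\quad r,\quad|\bu-\bn|,\quad|\ba-\bn|,\quad|\bu-\ba|
\]
lie within a factor $4$ of $p,R,\theta,\phi,\sigma$ respectively. The cell is \emph{collinear} if $\theta\le2^{-10}\phi$ and $\sigma=\phi$. We put
\be\label{defW}
h_p=h\big(\tfrac14\max\{p,1\}\big),\qquad\nu_p=1+\frac\tau{h_p},\qquad W_p=p\sqrt{\tau\nu_p},\qquad\mc W=\sum_{p\le4P}W_p.
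\ee
\end{definition}

The cells cover all sources up to a null set. Only those with $p\le4P$, $R\le4$ and $\theta,\phi,\sigma\le8$ matter. By the triangle inequality, the two largest of $\theta,\phi,\sigma$ are comparable in a nonempty cell.

We have $p\,h_p^{-1/2}\lesssim\kappa^{-1}(P+\sqrt{pP\log P})$ for $p\ge1$, and $p\,h_p^{-1/2}\lesssim\kappa^{-1}pP$ for $p\le1$. Therefore
\be\label{sumW}
\tau P\lesssim\mc W\lesssim P\sqrt\tau+\kappa^{-1}\tau P\log P\le2\kappa w.
\ee

\subsection{The decomposition of the force}

By \eqref{LW}, the force kernel of a source is $\mc K=\mc E+a\times(n\times\mc E)=d_a\mc E+(a\cdot\mc E)n$. For a parameter $\bb=(b,b_4)\in\R^4$, we define
\be\label{defA}
\mc A(\bb)=\frac2{r|\bu-\bn|^2}\Big(u-n+\frac{2(b-n)\cdot(u-n)-|\bu-\bn|^2}{|\bb-\bn|^2}\,n\Big).
\ee
Let $\mc D$ denote the derivative in $t$ at a fixed label \emph{and fixed $\bb$}. The next identity is that of \cite[Lemma 6.1]{OAI}, with the velocity of the receiver frozen.

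\begin{lemma}\label{identity}
At $\bb=\ba(t)$ we have
\[
\mc K=-\mc D\mc A-\mc R,\qquad\mc R:=\frac{1-a\cdot u}{r^2d_ud_a}\Big(a-\frac{1-|a|^2}{d_a}n\Big).
\]
\end{lemma}
\begin{proof}
Regard $\ba$ as constant and $(t,x)$ as variable, so that $\mc D=\p_t+a\cdot\nabla_x$. For a function $g(s,x)$, put $\langle g\rangle=\int g\,\delta(t-s-|x-Y(s)|)\,ds=g/d_u$. Then
\[
\nabla_x\langle g\rangle=\langle\nabla_xg\rangle-\p_t\langle ng\rangle,\qquad\mc D\langle g\rangle=\langle a\cdot\nabla_xg\rangle+\p_t\langle d_ag\rangle.
\]
Let $\epsilon=1-a\cdot u$. Writing the Lorentz force in terms of the potentials, and simplifying \eqref{defA} for a unit vector $\bb$, we get
\[
\mc K=-\mc D\Big\langle\frac ur\Big\rangle-\nabla_x\Big\langle\frac\epsilon r\Big\rangle,\qquad\mc A=\Big\langle\frac ur\Big\rangle-\Big\langle\frac{\epsilon n}{rd_a}\Big\rangle.
\]
The terms with $\p_t$ cancel in $\mc K+\mc D\mc A$, which therefore equals $-\big\langle\epsilon\big(\nabla_x\frac1r+a\cdot\nabla_x\frac n{rd_a}\big)\big\rangle$. At fixed $s$ we have $a\cdot\nabla_xn=(a-(1-d_a)n)/r$ and $a\cdot\nabla_x(rd_a)=1-|a|^2-d_a$. Substituting these gives $-\mc R$.
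\end{proof}

Fix $0\le\zeta\in C_c^\infty((\frac12,2))$ with $\sum_{\lambda\text{ dyadic}}\zeta(\cdot/\lambda)=1$ on $(0,\infty)$. For a collinear cell $\cc$, we define
\[
\chi_\cc(\bb)=\zeta\Big(\frac{v^0}p\Big)\zeta\Big(\frac rR\Big)\zeta\Big(\frac{|\bu-\bn|}\theta\Big)\zeta\Big(\frac{|\bb-\bn|}\phi\Big),\qquad\Psi_\cc(t,\bb)=\int e_z\chi_\cc\mc A\,d\mu.
\]
If $|\bb-\ba(t)|\le\phi/8$, then $\chi_\cc$ is supported in $\cc$. The sum $\chi=\sum_\cc\chi_\cc$ over all collinear cells depends only on $|\bu-\bn|$ and $|\bb-\bn|$. It equals $1$ when their ratio is at most $2^{-12}$, and $0$ when it is at least $2^{-8}$.

New labels enter the cone as $t$ increases. Hence, for almost every $t$,
\be\label{dPsi}
\p_t\Psi_\cc=\int e_z\mc D(\chi_\cc\mc A)\,d\mu+\beta_\cc,\qquad\beta_\cc:=\sum_ke_k\int_{|y-X(t)|=t}\int d_a\chi_\cc\mc A\,f_k(0,y,v)\,dv\,dS.
\ee
Combining \eqref{LW}, Lemma \ref{identity} and \eqref{dPsi}, we obtain
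\be\label{decomp}
4\pi(E+a\times B)(t,X(t))=\mc F(t)-\sum_{\cc\text{ collinear}}(\p_t\Psi_\cc)(t,\ba(t)),
\ee
where, with $\bb=\ba(t)$,
\be\label{defF}
\mc F=O(1)+\sum_{\cc\text{ collinear}}\beta_\cc+\int e_z\big[(1-\chi)\mc K+(\mc D\chi)\mc A-\chi\mc R\big]d\mu.
\ee
These sums converge absolutely. Indeed, for a fixed system $p,\theta,\phi$ are bounded below, and the kernels are $O(r^{-2})$. We call $\mc F$ the \emph{non-collinear term}, and we call
\[
\mc Q_\cc(t):=\int_{\inf I}^t(\p_t\Psi_\cc)(t',\ba(t'))\,dt'
\]
the \emph{collinear terms}.

\begin{lemma}\label{kernels}
On a cell, put $Z=\dfrac\phi{\theta^2pR}(G+\theta|B|)$.
\begin{enumerate}[(i)]
\item If $\phi\lesssim\theta$, then $d_u|\mc K|\lesssim(p\theta R^2)^{-1}+Z$.
\item If the cell is collinear, $|\bb-\ba(t)|\le\phi/8$ and $i\in\{0,1\}$, then
\[
d_u|\chi_\cc\mc A|\lesssim\frac\theta{\phi R},\qquad\phi^id_u|\nabla_\bb^i\mc D(\chi_\cc\mc A)|\lesssim\frac\phi{\theta R^2}+Z,\qquad\phi^i|\nabla_\bb^i\beta_\cc|\lesssim p^3\theta\phi^3R\,\mathbf 1_{p\le4C_0}.
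\]
\item At $\bb=\ba(t)$, the function $\chi\mc R$ vanishes unless $\theta\lesssim\phi\sim\sigma$, and $d_u|\chi\mc R|\lesssim R^{-2}$. The function $(\mc D\chi)\mc A$ vanishes unless $\theta\sim\phi\sim\sigma$, and $d_u|(\mc D\chi)\mc A|\lesssim R^{-2}+Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $|a\cdot(n-u)|=|(a-n)\cdot(n-u)+d_u|\lesssim\theta^2$ and $1-|u|^2=(M/v^0)^2\lesssim\theta/p$. So the first term of $\mc E$ contributes $(p\theta R^2)^{-1}$.

The numerator of the second term is orthogonal to $n$. Its size is $O(\theta^2|\dot\bu|)$, because $n\cdot\dot u=(\bn-\bu)\cdot\dot\bu$. For $y\perp n$ we have $|d_ay+(a\cdot y)n|\lesssim\phi|y|$. By \eqref{accel}, the second term contributes $Z$.

(ii) Regard $\chi_\cc\mc A$ as a function of $v^0,r,n,\bu-\bn,\bb-\bn$. By \eqref{defA}, it has size $(R\theta\phi)^{-1}$, and derivatives in these variables cost $p^{-1},R^{-1},1,\theta^{-1},\phi^{-1}$ respectively. By \eqref{rates} and \eqref{accel},
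\[
\frac{|\mc Dr|}R+\frac{|\mc Dn|}\theta\lesssim\frac{\phi^2}{\theta^2R},\qquad\frac{|\mc Dv^0|}p+\frac{|\mc D\bu|}\theta\lesssim\frac{\phi^2}{\theta^3p}(G+\theta|B|).
\]
Since $d_u\sim\theta^2$, the first two bounds follow. In $\beta_\cc$ we have $d_a\sim\phi^2$, the variable $y$ ranges over an area $O(R^2\phi^2)$, and $v$ ranges over a volume $O(p^3\theta^2)$. This gives the third bound.

(iii) The support properties follow from those of $\chi$. On the support of $\chi$ we have $1-a\cdot u=d_a+a\cdot(n-u)\lesssim d_a$, and $1-|a|^2\le2d_a$ always holds. This bounds $\mc R$. The last bound follows from the computation in (ii) with $\theta\sim\phi$.
\end{proof}

\subsection{Proof of Theorem \ref{momentum}}\label{proofmomentum}

By \eqref{motion}, \eqref{decomp}, and Propositions \ref{propnoncol} and \ref{propcol} below, the assumption \eqref{bootstrap} implies
\[
[\bV_X]_I\lesssim\tau+\int_I|\mc F|\,dt+\sum_{\cc\text{ collinear}}[\mc Q_\cc]_I\lesssim\mc W.
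\]
In view of \eqref{sumW}, we can fix $\kappa$ and $C$, depending only on $C_0$ and the charges, so that
\be\label{improved}
[\bV_X]_I\le C\big(P\sqrt\tau+\kappa^{-1}\tau P\log P\big)\le w/8.
\ee

We now remove the assumption. For a fixed system, $V^0$ is bounded below and $\bV$ is Lipschitz, uniformly over the particles. Hence the ratio of the two sides of \eqref{bootstrap} vanishes at $t=0$ and is Lipschitz in $t$, uniformly over the particles. Its supremum over all particles and all $t\le T'$ is therefore continuous in $T'$. Applying \eqref{improved} on $\mc C\cap\{t\le T'\}$ shows that this supremum is at most $1/2$ whenever it is at most $1$. So \eqref{improved} holds unconditionally, for every $P\ge3$ that bounds the energies.

For $2^{i-2}>\max\{C_0,1\}$, let $t_i$ be the first time at which some particle has energy $2^i$, if there is such a time. Apply \eqref{improved} on $\mc C\cap\{t\le t_i\}$ with $P=w=2^i$. That particle had energy larger than $2^{i-1}$ throughout $[t_i-h(w),t_i]\cap[0,T]$. Hence
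\[
t_i-t_{i-1}\ge\frac{\kappa^2}{i\log2}.
\]
Since $\sum1/i$ diverges and $T\le1$, the index $i$ is bounded. This proves $V^0\lesssim1$.

We can now take $P\sim1$, so that $h(w)\sim w^2$. Let $t'<t$, and let $w_*$ be the maximum of $V^0$ on $[t',t]$. If $t-t'\ge h(w_*/2)$, then $|\bV(t)-\bV(t')|\le2w_*\lesssim(t-t')^{1/2}$. Otherwise \eqref{improved} prevents $V^0$ from taking the value $w_*/2$ after it takes the value $w_*$. Then $V^0(t)>w_*/2$, and \eqref{improved} applies with $\tau=t-t'$. \qed

\subsection{Proof of Theorems \ref{main} and \ref{massive}}\label{proofmain}

\begin{proof}[Proof of Theorem \ref{massive}]
Suppose that $T^*<\infty$ in Lemma \ref{GS}. For $t<T^*$ the particles stay in $\{|x|\le2T^*+2-t\}$. After the scaling \eqref{scaling} with $\lambda=2T^*+2$, the solution on $[0,T]$ is a system with $M=m$ whose size is independent of $T<T^*$. Theorem \ref{momentum} bounds the momenta, which is a contradiction. So the solution is global.

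Now let $T_m>0$. Lemma \ref{conformal} and Theorem \ref{momentum} give $\tilde v^0\lesssim1$ for $t\le T_m$. By \eqref{confenergy}, this is \eqref{support}, because $\bar t-|x|\sim1+|t-|x||$ for $|x|\le1+t$. Put $\tau_\pm=\bar t\pm|x|$ and $v_\perp=v-v_rx/|x|$. Since $|v_\perp|^2\le(v^0-v_r)(v^0+v_r)$, the momentum support lies in the cylinder
\be\label{cylinder}
|v_r|\lesssim\tau_-^{-2},\qquad|v_\perp|\lesssim\tau_+^{-1}\tau_-^{-1}.
\ee
Its volume is $O(\tau_+^{-2}\tau_-^{-4})$, which proves \eqref{decay}.
\end{proof}

We record one more consequence of Theorem \ref{momentum}. The vector fields $\p_{x_i}$ and $x_i\p_t+t\p_{x_i}$ have polynomial coefficients in $(\tilde t,\tilde x)$. Pairing them with $\xi$, we see that $v$ and $v^0x-tv$ are polynomials in $(\tilde t,\tilde x,\tilde v^0,\tilde v)$. So along each characteristic $(X,V)$ in the support, for $t,t'\in[0,T_m]$ and $\mathsf Z=V^0X-tV$,
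\be\label{holder}
|V(t)-V(t')|+|\mathsf Z(t)-\mathsf Z(t')|\lesssim|\tilde t(t,X(t))-\tilde t(t',X(t'))|^{1/2}\lesssim|t-t'|^{1/2}.
\ee

\begin{proof}[Proof of Theorem \ref{main}]
Let $(f_k^m,E^m,B^m)$ be the solutions given by Theorem \ref{massive}. Here $\hat v=v/|v|$, and $\hat v_m$ is the velocity for the mass $m$.

\smallskip
\noindent$\bullet$\quad\emph{Construction of the solution, and the proof of (i).}
Let $\eta_k^m$ be the image of $f_{k,0}\,dx\,dv$ in $C([0,\infty);\R^6)$ under the characteristics stopped at $T_m$. By \eqref{holder}, these measures are supported in a fixed compact set. By conservation of energy, $(E^m,B^m)$ is bounded in $L^\infty_tL^2_x$. Along a sequence $m\to0$, we may thus assume that $\eta_k^m\to\eta_k$ narrowly and $(E^m,B^m)\to(E,B)$ weakly-$*$. The marginal of $\eta_k$ at time $t$ has a density $f_k(t)\le\|f_{k,0}\|_{L^\infty}$, and $f_k^m(t)\to f_k(t)$ weakly-$*$.

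Every path in the support of $\eta_k$ is a locally uniform limit of characteristics. It therefore satisfies $|X|\le1+t$, \eqref{support} and \eqref{holder} with $m=0$, and $\dot X=\hat V$ wherever $V\ne0$. Hence \eqref{cylinder} and \eqref{decay} hold for $f_k$.

On a bounded time interval the $f_k^m$ are uniformly bounded and have a common compact support. So $(E^m+\hat v_m\times B^m)f_k^m$ is bounded in $L^2$. Let $\varphi\in C_c^\infty(\R^3\setminus\{0\})$. We apply Lemma \ref{averaging} after a cutoff in time, and use the equation to bound the time derivative of $\int f_k^m\varphi\,dv$ in $L^2_tH^{-1}_x$. By the Aubin-Lions lemma, this average converges strongly in $L^2_{t,x}$. By approximation in $L^1_v$, so do $\int f_k^m\varphi\,dv$ and $\int f_k^m\hat v_m\varphi\,dv$ for every bounded $\varphi$. We can thus pass to the limit in all terms of \eqref{VM}. Since $j\in L^\infty_tL^2_x$, the field is continuous in $L^2$.

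By \eqref{decay}, the integral of $f_k(t)$ over $\{t-|x|\ge L\}$ is $O(L^{-3})$. For a fixed large $L$, at least half of the conserved integral of $f_k$ therefore lies in a shell of volume $O((1+t)^2)$. This gives the lower bound in (i).

\smallskip
\noindent$\bullet$\quad\emph{Scattering of the particles.}
Along each path, $\tilde t$ is monotone and bounded. By \eqref{holder}, $V(t)$ and $\mathsf Z(t)$ have limits $V_+$ and $\mathsf Z_+$. By \eqref{cylinder}, for every $t$ and $\delta>0$,
\[
\eta_k\{|V(t)|\le\delta\}\lesssim\delta\int_{|x|\le1+t}\tau_+^{-2}\tau_-^{-2}\,dx\lesssim\delta.
\]
By Fatou's lemma, $V_+\ne0$ almost everywhere. So $X-t\hat V=\mathsf Z/|V|$ converges almost everywhere as well. The measure $f_k(t,x+t\hat v,v)\,dx\,dv$ is the image of $\eta_k$ under $(X(t)-t\hat V(t),V(t))$. It therefore converges narrowly, without loss of mass. The densities are uniformly bounded, so they converge weakly in $L^1$ to a bounded function.

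\smallskip
\noindent$\bullet$\quad\emph{Scattering of the field.}
By \eqref{decay}, the gradient part of $E$ satisfies $\|\nabla\Delta^{-1}\rho\|_{L^2}\lesssim\|\rho\|_{L^{6/5}}\lesssim t^{-1/3}$ for $t\ge1$. For the divergence free part we use Duhamel's formula and duality. It suffices to prove that
\be\label{duality}
\int_{t_0}^\infty\int|j\cdot E'|\,dx\,dt\lesssim t_0^{-1/2},\qquad t_0\ge1,
\ee
for every smooth vacuum solution $(E',B')$ of unit energy.

Since $|v_\perp|/|v|\le|v_\perp/v_r|^{1/2}$, \eqref{cylinder} shows that the tangential part of $j$ is $O(\tau_+^{-5/2}\tau_-^{-7/2})$. Its $L^2_x$ norm is $O(t^{-3/2})$, which is acceptable in \eqref{duality}. For the radial part, we integrate over the cones $t-|x|=s$, $s\ge-1$. On each of them, the energy flux bounds the $L^2(dx)$ norm of $E'\cdot x/|x|$. By \eqref{decay}, the $L^2(dx)$ norm of $j\mathbf 1_{t\ge t_0}$ on the cone is $O((2+s)^{-4}t_0^{-1/2})$. Integrating in $s$ gives \eqref{duality}, and (ii) follows.

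\smallskip
\noindent$\bullet$\quad\emph{Classical solutions.}
Let $(f_k',E',B')$ be as in (iii). Its field is Coulomb for $|x|\ge1+t$. Put $g_k=f_k^m-f_k'$ and $\mathsf D=(E^m-E',B^m-B')$. Let $\delta_m$ be the $L^2$ norm of $\hat v_m-\hat v$ on a fixed ball containing all momentum supports. Such a ball exists by \eqref{support}, and $\delta_m\to0$.

Applying the Vlasov operator of the massive solution to $g_k$ gives
\[
-(\hat v_m-\hat v)\cdot\nabla_xf_k'-e_k\big(E^m-E'+\hat v_m\times(B^m-B')+(\hat v_m-\hat v)\times B'\big)\cdot\nabla_vf_k'.
\]
The $L^2$ norm of this is $O(\|\mathsf D\|_{L^2}+\delta_m)$, with a constant that depends on the classical solution but not on $m$. The difference of the currents is $O(\sum_k\|g_k\|_{L^2}+\delta_m)$ in $L^2$. By the energy estimates and Gronwall's inequality, $g_k$ and $\mathsf D$ tend to zero in $L^2$ on $[0,T]$. This proves (iii).
\end{proof}

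\section{Estimates for the non-collinear term}\label{noncol}

In the rest of the paper, the assumption \eqref{bootstrap} is in force. For a cell $\cc$, we put
\[
\varrho(t,y)=\int\mathbf 1_\cc\,f(t-r,y,v)\,dv,\qquad\mc N=\int_I\int\varrho\,dy\,dt,\qquad\mc S=\int_I\int Z\varrho\,dy\,dt,
\]
and $\psi=\max\{\theta,\phi\}$, $\vartheta=\min\{\theta,\sigma\}$, $\Lambda=\nu_p\psi\sigma^{-5/2}$. Note that $\Lambda\gtrsim1$.

\begin{lemma}\label{occupation}
For every cell we have $\varrho\lesssim p^3\vartheta^2$ and
\[
\textup{(a)}\ \mc N\lesssim\tau p^3\vartheta^2\phi^2R^3,\qquad\textup{(b)}\ \mc N\lesssim\frac\tau{p\theta^2},\qquad\textup{(c)}\ \mc N\lesssim\frac{\tau+R}{p\phi^2},\qquad\textup{(d)}\ \mc N\lesssim\frac{\Lambda R}{p\psi^2}.
\]
\end{lemma}
\begin{proof}
Postponed to section \ref{proofocc}.
\end{proof}

\begin{lemma}\label{splitS}
We have $\mc S\lesssim\mc S_1+\mc S_2$, where
\[
\mc S_1=\frac{\psi\vartheta\sqrt{\tau p\,\mc N}}{\theta^2R},\qquad\mc S_2=\frac\vartheta\theta\sqrt{\frac{p\,\mc N}R}.
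\]
Moreover, the sum of $\mc S_2$ over all cells is $O(\mc W)$.
\end{lemma}
\begin{proof}
By \eqref{energy}, $\|G\|_{L^2_{t,y}}\lesssim\sqrt\tau$. As in \cite{Pal}, the map $(t,y)\mapsto(s,y)$ is injective, with Jacobian $d_a$. On the projection of the cell, $d_a\sim\phi^2$ and $s$ ranges over an interval of length $\tau+4R$. So $\|B\|_{L^2_{t,y}}\lesssim\sqrt{\tau+R}/\phi$ there. Since $\|\varrho\|_{L^2}^2\lesssim p^3\vartheta^2\mc N$, the first claim follows from Cauchy-Schwarz.

By (a) and (b),
\[
\mc S_2\lesssim\sqrt\tau\,\frac\vartheta\theta\min\Big\{p^2\theta\phi R,\frac1{\theta\sqrt R}\Big\}.
\]
For fixed $\theta$ and $\phi$, the sum of $\vartheta/\theta$ over $\sigma$ is bounded, since $\sigma\lesssim\theta$ or $\sigma\sim\phi$. By \eqref{dyadic}, the sum over $\theta$ is then $O(p\sqrt\tau\,\phi^{1/2}R^{1/4})$. The sum over $\phi$ and $R$ is $O(W_p)$.
\end{proof}

\begin{proposition}\label{propnoncol}
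We have $\int_I|\mc F|\,dt\lesssim\mc W$.
\end{proposition}
\begin{proof}
By Lemma \ref{kernels}(ii), $\sum_\cc|\beta_\cc|\lesssim1$. Hence \eqref{defF}, \eqref{labels} and Lemma \ref{kernels} give
\[
\int_I|\mc F|\,dt\lesssim\tau+\sum_{\phi\lesssim\theta}\Big(\mc S+\frac{\mc N}{p\theta R^2}\Big)+\sum_{\theta\lesssim\phi\sim\sigma}\frac{\mc N}{R^2}.
\]
In the first sum we have $\psi\sim\theta$ and $\vartheta\sim\sigma\lesssim\theta$.

\smallskip
\noindent$\bullet$\quad\emph{The estimate of $\mc S$.} By Lemma \ref{splitS}, only $\mc S_1$ remains. By (a), (d) and \eqref{dyadic},
\[
\sum_R\mc S_1\lesssim\sum_R\min\Big\{\frac{\tau p^2\sigma^2\phi\sqrt R}\theta,\frac{\sigma\sqrt{\tau\Lambda}}{\theta^2\sqrt R}\Big\}\lesssim p\,\tau^{3/4}\nu_p^{1/4}\sigma^{7/8}\phi^{1/2}\theta^{-5/4}.
\]
We have $p\,\tau^{3/4}\nu_p^{1/4}\le W_p$. The sum over $\sigma,\phi\lesssim\theta$ is thus $O(W_p\theta^{1/8})$, which is summable in $\theta$.

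\smallskip
\noindent$\bullet$\quad\emph{The estimate of $\mc N/(p\theta R^2)$.} By (a), (b) and \eqref{dyadic},
\[
\sum_R\frac{\mc N}{p\theta R^2}\lesssim\sum_R\min\Big\{\frac{\tau p^2\sigma^2\phi^2R}\theta,\frac\tau{p^2\theta^3R^2}\Big\}\lesssim\tau p^{2/3}\sigma^{4/3}\phi^{4/3}\theta^{-5/3}.
\]
The sum over the remaining parameters is $O(\tau P^{2/3})$.

\smallskip
\noindent$\bullet$\quad\emph{The estimate of $\mc N/R^2$.} Here $\Lambda\sim\nu_p\phi^{-3/2}$. By (a), (d) and \eqref{dyadic},
\[
\sum_R\frac{\mc N}{R^2}\lesssim\sum_R\min\Big\{\tau p^3\theta^2\phi^2R,\frac{\nu_p}{p\phi^{7/2}R}\Big\}\lesssim W_p\theta\phi^{-3/4}.
\]
The sum over $\theta\lesssim\phi$ is $O(W_p\phi^{1/4})$, which is summable in $\phi$.

\smallskip
Since $\tau P\lesssim\mc W$, the proposition follows.
\end{proof}

\section{The variation estimate of the collinear terms}\label{col}

\begin{proposition}\label{propcol}
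We have $\sum_{\cc\textup{ collinear}}[\mc Q_\cc]_I\lesssim\mc W$.
\end{proposition}
\begin{proof}
In a collinear cell, $\psi=\sigma=\phi$, $\vartheta=\theta$ and $\Lambda=\nu_p\phi^{-3/2}$. We apply Lemma \ref{young} to $\Psi_\cc$, which is allowed since $[\ba]_I\le1$. We have $\varrho\lesssim p^3\theta^2$ on a set of $y$ of volume $O(R^3\phi^2)$. By \eqref{labels}, \eqref{dPsi} and Lemma \ref{kernels}(ii), we can therefore take, up to constants,
\[
A'=p^3\theta^3R^2\phi^{-1/2},\qquad H=\Gamma+\mc S_1+\mc S_2+\tau p^3\theta\phi^3R\,\mathbf 1_{p\le4C_0},\qquad\Gamma:=\frac{\phi\,\mc N}{\theta R^2}.
\]
The function $\Phi(H)=\min\{H,H^{2/3}A'^{1/3}\}$ is increasing and subadditive. The last two terms of $H$ have total sum $O(\mc W)$, by Lemma \ref{splitS} and direct summation. It remains to sum $\Phi(\Gamma)$ and $\Phi(\mc S_1)$.

\smallskip
\noindent$\bullet$\quad\emph{The estimate of $\Phi(\Gamma)$.} Fix $p$ and $\phi$. By (a), (d) and (b) respectively,
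\[
\Gamma\lesssim\tau p^3\theta\phi^3R,\qquad\Gamma\lesssim\frac{\nu_p}{p\theta\phi^{5/2}R},\qquad\Gamma\lesssim\frac{\tau\phi}{p\theta^3R^2}.
\]
Put $W=W_p\phi^{1/4}$, $\alpha=\tau p^3\theta\phi^3R/W$ and $\beta=A'/W$. The product of the first two bounds is $W^2$, and the product of the third with $A'$ is at most $W^2$. Hence $\Gamma\lesssim W\min\{\alpha,\alpha^{-1},\beta^{-1}\}$. Considering $\beta\le1$ and $\beta\ge1$ separately, we get
\[
\Phi(\Gamma)\lesssim W\min\{\alpha,\alpha^{-1}\}^{2/3}\min\{\beta,\beta^{-1}\}^{1/3}.
\]
Now $\alpha$ and $\beta$ are fixed multiples of $\theta R$ and $\theta^3R^2$, and the map $(\theta,R)\mapsto(\theta R,\theta^3R^2)$ is injective on dyadic pairs. So the sum over $\theta$ and $R$ is $O(W_p\phi^{1/4})$. The total sum is $O(\mc W)$.

\smallskip
\noindent$\bullet$\quad\emph{The estimate of $\Phi(\mc S_1)$.} By (a),
\[
\mc S_1\lesssim\tau p^2\phi^2R^{1/2}\le S':=W_p^2\phi^2R^{1/2}.
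\]
By (c) and (d) respectively,
\[
\mc S_1\lesssim\frac{W_p}{p\theta R},\qquad\mc S_1\lesssim\frac{W_p}{p\theta\phi^{3/4}R^{1/2}}.
\]
Their geometric mean gives $\mc S_1\lesssim S'':=W_p(p\theta)^{-1}\phi^{-3/8}R^{-3/4}$. Therefore
\[
\Phi(\mc S_1)\lesssim\min\big\{S'',(S'S''A')^{1/3}\big\}.
\]
The two entries are proportional to $\theta^{-1}$ and $\theta^{2/3}$. By \eqref{dyadic},
\[
\sum_\theta\Phi(\mc S_1)\lesssim\big(S'S''^{\,3}A'\big)^{1/5}=W_p\,\phi^{3/40}R^{1/20}.
\]
The sum over $\phi$, $R$ and $p$ is $O(\mc W)$.
\end{proof}

\section{Proof of Lemma \ref{occupation}}\label{proofocc}

The bound on $\varrho$ is \eqref{volume} with $\bb=\bn$ and with $\bb=\ba$. For fixed $t$, the variable $y$ ranges over a set of volume $O(R^3\phi^2)$, which gives (a). The cone estimate in \eqref{energy} gives (b). By \eqref{labels} and \eqref{rates},
\be\label{twotimes}
\mc N=\iint\frac{\mathbf 1_\cc}{d_u}\,dt\,d\mu=\iint\frac{\mathbf 1_\cc}{d_a}\,ds\,d\mu.
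\ee
At each time $s$, the particles of energy $\sim p$ have measure $O(1/p)$ by \eqref{energy}. The second formula thus gives (c). The same proofs show that any subinterval $I'\subset I$ contributes at most
\be\label{short}
O\Big(\frac{|I'|+R}{p\psi^2}\Big)
\ee
to $\mc N$. For (d), we distinguish three cases.

\smallskip
\noindent$\bullet$\quad\emph{The case $R\ge\tau/\Lambda$.} Then (d) follows from \eqref{short} with $I'=I$.

\smallskip
\noindent$\bullet$\quad\emph{The case $R<\tau/\Lambda$ and $\sigma\min\{p,w\}\le100$.} The ratio of the bound (a) to the bound (d) is at most
\[
\frac{\tau p^4\sigma^2\psi^4R^2}\Lambda\le\Big(\frac\tau\Lambda\Big)^3p^4\sigma^2\psi^4\lesssim\Big(\frac\tau{\nu_p}\Big)^3p^4\sigma^6.
\]
This is bounded if $p\le1$. If $p\ge1$, then $\tau/\nu_p\le\min\{\tau,h_p\}\le\min\{p,w\}^2/P^2$. The ratio is then $O(p^4/P^6)$, which is bounded as well.

\smallskip
\noindent$\bullet$\quad\emph{The case $\sigma\min\{p,w\}>100$.} Then $p\ge1$. Since $M\le1$, the last components of $\bu$ and $\ba$ lie in $[0,\sigma/25]$. Hence
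\be\label{relvel}
|u(s)-a(t)|\ge\sigma/5\qquad\text{on the cell}.
\ee
Split $I$ into $O(\nu_p)$ intervals $J$ of length at most $h_p$. It suffices to show that the times $t\in J$ contribute $O(R\sigma^{-5/2}/(p\psi))$ to $\mc N$. By \eqref{short}, we may discard those with $t\le\inf J+4R$. For the remaining ones, both $s$ and $t$ lie in $J$.

Consider a label that lies in the cell for some such pair $(s,t)$. Let $s_*$ be the supremum of the corresponding times $s$. Then $V^0(s_*)\ge p/4$, so $h(V^0(s_*))\ge h_p\ge|J|$. By \eqref{bootstrap}, we have $V^0\ge p/8$ and $[\bu]\le1$ on $J_*=[\inf J,s_*]$. The energy bound at time $\inf J$ shows that all these labels together have measure $O(1/p)$.

Fix one of them. Since also $[\ba]_I\le1$, we can split $J$ into $O(\sigma^{-3/2})$ intervals $J'$ such that $\ba$ oscillates by at most $\sigma/20$ on $J'$, and so does $\bu$ on $J'\cap J_*$. Consider the pairs $(s,t)$ in the cell with $s\in J'$. Those with $s>\sup J'-4R$ have $s$ in an interval of length $4R$. For the others we have $[s,t]\subset J'$, and so
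\be\label{close}
|X(s)-Y(s)|=\Big|rn-\int_s^ta(t')\,dt'\Big|\le r\big(|n-a(t)|+\sigma/20\big)\lesssim R\psi.
\ee
If there is such a pair, then by \eqref{relvel} the derivative $\dot X-\dot Y$ stays, throughout $J'\cap J_*$, within $\sigma/10$ of a fixed vector of length at least $\sigma/5$. The component of $X-Y$ along this vector increases at a rate at least $\sigma/10$. Hence \eqref{close} confines $s$ to an interval of length $O(R\psi/\sigma)$.

Since $0\le t-s\le4R$ and $\sigma\lesssim\psi$, the set of times $s$ and the set of times $t$ that come from $J'$ both have measure $O(R\psi/\sigma)$. We use the first formula in \eqref{twotimes} if $\theta\ge\phi$, and the second otherwise. The contribution of $J$ is then at most a constant times
\[
\frac1p\cdot\sigma^{-3/2}\cdot\frac{R\psi}\sigma\cdot\frac1{\psi^2}=\frac{R\sigma^{-5/2}}{p\psi}.
\]
This proves (d). \qed

\end{document}
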